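\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\title{Poisson boundaries of random walks on $\mathrm{Diff}(S^1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{ass}{Assumption}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{Def}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ep}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\PSL}{\mathrm{PSL}_2(\R)}

\begin{document}
\maketitle

\begin{abstract}
We consider random walks whose steps are drawn from a finite set of smooth diffeomorphisms of the circle with no common invariant probability measure. Outside finitely many points the compositions contract, and after rescaling they converge to an affine structure. We prove that this structure is the Poisson boundary of the walk, unless the group is smoothly conjugate into a finite cover of $\PSL$, in which case the conclusion can fail. No discreteness, minimality or separation hypothesis is made. In particular we identify the Poisson boundary of Thompson's group $T$ for every finitely supported generating measure. The proof rests on a maximum principle for the diffeomorphisms that compare two trajectories.
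\end{abstract}

\section{Introduction}

This paper is about the information that survives in a long composition $f^n=f_{n-1}\cdots f_0$ of independent random diffeomorphisms of the circle. Our starting point is a theorem of Malicet \cite{Malicet}: if the maps have no common invariant probability measure, then almost surely the $f^n$ contract exponentially outside a finite random set $\Xi$. This set is an asymptotic invariant of the trajectory, and one would like to know all the others. The space of all asymptotic invariants is the \emph{Poisson boundary} of the walk. What is known about it depends on the group generated by the steps.\\

--\underline{Discrete case}: Here $\Xi$ is often the only invariant. Ledrappier \cite{Ledrappier} proved this for discrete subgroups of $\PSL$, and Deroin \cite{Deroin} extended it to groups of diffeomorphisms satisfying a local discreteness condition.\\

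--\underline{Non discrete case}: Here the circle may be too small. For rational matrices the missing information lies in $p$-adic flag manifolds (Brofferio and Schapira \cite{BS}). Deroin and Navas asked whether the circle is the Poisson boundary of Thompson's group $T$. Gilabert Vio, Kravaris and Silva \cite{GKS} showed that it is not, and that the same holds for all minimal proximal actions that are not topologically free. Earlier, Kaimanovich \cite{KaimF} had built a non trivial boundary of Thompson's group $F$ from breakpoints. These results on Thompson's groups exhibit new invariants without showing that they are all of them. To our knowledge, no general description was available for non discrete groups of diffeomorphisms.\\

We give one description that covers both cases. Rescale $f^n$ so that its derivative at a given point is $1$. The rescaled maps converge, and the limit is an \emph{affine structure} on $S^1\setminus\Xi$. We prove that this structure is the whole Poisson boundary, provided that the group is not projective. For instance, adding a single non-M\"obius smooth diffeomorphism to any dense finitely generated subgroup of $\PSL$ produces a group to which the result applies.

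By the entropy criterion of Kaimanovich \cite{Kaim}, we must show that the affine structure determines $f^N$ up to $o(N)$ bits. It is not hard to see that it nearly determines $f^N$ up to a $C^r$-small error. However, in a non discrete group exponentially many words may be that close to each other, with no useful lower bound on their distances. A similar difficulty appears for self-similar measures, where Hochman \cite{Hochman} deals with it by a separation hypothesis.

The key of the proof is a self-improvement. Let $e$ be the entropy per step that is hidden in this way. We cut the word into periods, each made of a block between two longer spacers. Learning the spacers costs $e$ per step. Once they are known, the blocks cost nothing: the diffeomorphisms comparing two candidates obey a maximum principle, which makes them arbitrarily small far from the ends of the word. Hence $e\leq(1-c)e$ for some $c>0$, and $e=0$.

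Several ingredients have precedents. The rescaled limits are non-stationary linearizations \cite{GK}; B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT} use limits of this type to study separation for analytic iterated function systems. The attracting and repelling sets of smooth walks are studied in detail by He, Jiao and Xu \cite{HJX}. Bounding a conditional entropy by revealing cheap data is the method of \cite{LP,FS,CFFT}. Our rigidity step (Proposition \ref{rigidity}) is in the spirit of the work of Ghys \cite{Ghys} on invariant projective structures.

\section{Statements of the results}

\subsection{The main theorem}

Let $S^1=\R/\Z$. Let $\nu$ be a probability measure on $\mathrm{Diff}^\infty_+(S^1)$ with finite support $\cS$, and let $G$ be the group generated by $\cS$. We do not ask that $\nu$ be symmetric, nor that $\cS$ generate $G$ as a semigroup. Let $(\Omega,\P)=(\cS^\Z,\nu^\Z)$, with the shift $T$. For $\omega=(f_k)_{k\in\Z}$, $n\geq0$ and $a,b\in\Z$ we put
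$$f^n=f_{n-1}\cdots f_0,\qquad f^{-n}=f_{-n}^{-1}\cdots f_{-1}^{-1},\qquad f^{a,b}=f^b(f^a)^{-1}.$$
We call $(f_k)_{k\geq0}$ the \emph{future} and $(f_k)_{k<0}$ the \emph{past} of $\omega$. The Poisson boundary of the walk is, as usual, that of the right random walk $(f^n)^{-1}=f_0^{-1}\cdots f_{n-1}^{-1}$. Its step distribution is the image $\check\nu$ of $\nu$ by inversion.

\begin{Def}
An \emph{affine structure} is a pair $(\Xi,[\phi])$. Here $\Xi\subset S^1$ is finite and non empty, $\phi:S^1\setminus\Xi\to\R$ is an increasing smooth diffeomorphism from each component onto $\R$, and $[\phi]$ is the class of $\phi$ modulo increasing affine maps on each component. The group $G$ acts on the space $\cA$ of affine structures by $g(\Xi,[\phi])=(g\Xi,[\phi\circ g^{-1}])$.
\end{Def}

Suppose that $G$ preserves no probability measure. We shall see in Proposition \ref{charts} that almost surely there is a finite set $\Xi$ such that, on each component of its complement and for any $y$ in that component,
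$$\frac{f^n-f^n(y)}{(f^n)'(y)}\xrightarrow[n\to+\infty]{}\phi .$$
This defines a point $\fa(\omega)=(\Xi,[\phi])$ of $\cA$. It depends only on the future and satisfies $\fa(\omega)=f_0^{-1}\fa(T\omega)$. Let $m$ be its law.

Denote by $S$ the Schwarzian derivative. We say that $G$ is \emph{projective} if it preserves a projective structure, that is, if there is a smooth function $q$ on $S^1$ with $(q\circ f)f'^2+Sf=q$ for every $f\in G$.

\begin{ass}\label{A}
The group $G$ preserves no probability measure on $S^1$ and is not projective.
\end{ass}

\begin{thm}\label{main}
Under Assumption \ref{A}, the space $(\cA,m)$ is the Poisson boundary of the random walk.
\end{thm}

In other words, the bounded $\check\nu$-harmonic functions on the monoid generated by $\cS^{-1}$ are exactly the functions $g\mapsto\int F(g\fa)\,dm(\fa)$ with $F\in L^\infty(\cA,m)$.

\begin{rem}\label{proj}
A projective group without invariant probability measure is smoothly conjugate into a finite cover of $\PSL$. Indeed, the developing map conjugates the lifts of its elements into the centralizer of the holonomy in the universal cover of $\PSL$. If the holonomy were not central, this centralizer would be abelian and $G$ would preserve a probability measure. So the holonomy is central, and the projective circle is a finite cover of $\R\mathrm P^1$.
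\end{rem}

\begin{rem}
Projective groups have to be excluded. For a subgroup of $\PSL$, the structure $\fa(\omega)$ is determined by the single point of $\Xi$. The Furstenberg entropy of the circle is at most the absolute value of the Lyapunov exponent \cite[Section 3]{Malicet}. Take $\nu$ uniform on $\{a^{\pm1},b^{\pm1}\}$, where $a$ and $b$ freely generate a dense subgroup and are close to the identity. The exponent is then smaller than the entropy $\frac12\log3$ of the walk, so the circle is not the Poisson boundary.
\end{rem}

\subsection{Two consequences}

Ghys and Sergiescu \cite{GS} showed that Thompson's group $T$ is topologically conjugate to a group of smooth diffeomorphisms. Fix such a realization.

\begin{cor}\label{thompson}
For every finitely supported probability measure whose support generates Thompson's group $T$, the Poisson boundary is $(\cA,m)$.
\end{cor}

The next statement holds however much the images of the maps overlap.

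\begin{cor}\label{free}
Under Assumption \ref{A}, suppose that $\cS$ freely generates a semigroup. Then $\fa(\omega)$ almost surely determines the whole sequence $(f_k)_{k\geq0}$.
\end{cor}

We do not treat groups with an invariant probability measure (such as Thompson's group $F$), measures with infinite support, or low regularity.

\subsection{Entropy at small scales}

Fix an integer $r\geq2$. For two maps $g,h$ and a point $x$, let
$$d_x(g,h)=\max\Big(\dist(g(x),h(x)),\ \max_{1\leq l\leq r}|g^{(l)}(x)-h^{(l)}(x)|\Big).$$
We put $d(g,h)=\sup_xd_x(g,h)$, $|u|_x=d_x(u,\id)$ and $\|u\|=d(u,\id)$. Shannon entropy is denoted by $H$.

\begin{Def}
We say that $\tilde g$ is \emph{$\delta$-related} to $g$ if $\tilde gu=vg$ for some diffeomorphisms $u,v$ with $\|u\|,\|v\|\leq\delta$. Let
$$e_N(\delta)=\sup_Z H(f^N\mid Z),\qquad e(\delta)=\varlimsup_{N\to\infty}\frac{e_N(\delta)}{N}.$$
The supremum is over all random sets $Z$ of products of $N$ elements of $\cS$, coupled with $f^N$ in any way, such that almost surely $f^N\in Z$ and any two elements of $Z$ are $\delta$-related.
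\end{Def}

The function $e$ is non decreasing and bounded by $\log|\cS|$. Theorem \ref{main} will be deduced from the following result.

\begin{thm}\label{entropy}
Under Assumption \ref{A}, if $r$ is large enough, then $\lim_{\delta\to0}e(\delta)=0$.
\end{thm}

\subsection{Scheme of the paper}
\begin{itemize}
\item In Section \ref{sec-charts} we attach a chart to the future and a chart to the past, and we show that no vector field is polynomial in both. This is the only place where non-projectivity is used.
\item In Section \ref{sec-compare} we compare two trajectories and prove the maximum principle.
\item In Section \ref{sec-proofs} we prove the results stated above.
\end{itemize}
Assumption \ref{A} is in force from now on.

\section{The charts of the past and of the future}\label{sec-charts}

\subsection{Construction of the charts}

We use the following results of Malicet \cite[Theorems 1 and 4 of the arXiv version]{Malicet}. They hold for every random walk on $\mathrm{Homeo}(S^1)$ without invariant probability measure, hence for both $(f^n)_{n\geq 0}$ and $(f^{-n})_{n\geq 0}$.
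\begin{enumerate}
\item[(M1)] There is $\lambda>0$ such that every given point almost surely has a neighbourhood whose $n$-th image has diameter at most $e^{-\lambda n}$ for all $n$.
\item[(M2)] Almost surely there is a finite set such that the images of every closed interval avoiding it shrink exponentially fast.
\end{enumerate}
We take the same $\lambda$ for the two walks.

We also need two elementary facts. First, for $f\in\cS\cup\cS^{-1}$, $x\in S^1$ and $0<\rho\leq1$, the map
\begin{equation}\label{zoom}
z\longmapsto\frac{f(x+\rho z)-f(x)}{\rho f'(x)}
\end{equation}
is $O(\rho)$-close to the identity in $C^k([-R,R])$, for any fixed $k$ and $R$. Now $\|g\circ h-h\|_{C^k}=O(\|g-\id\|_{C^k})$ when $h$ is bounded in $C^k$. By induction, a composition of maps \eqref{zoom} with scales $\rho_t$ is therefore $O(\sum\rho_t)$-close to the identity in $C^k([-R,R])$, provided that $\sum\rho_t$ is small.

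Secondly, if $\chi$ and $\chi^{-1}$ are bounded in $C^{r+1}$, the chain rule gives
\begin{equation}\label{conj}
C^{-1}|u|_x\leq|\chi u\chi^{-1}|_{\chi(x)}\leq C|u|_x,
\end{equation}
as long as $u(x)$ is in the domain of $\chi$ and the quantities compared are bounded.

\begin{prop}\label{charts}
Almost surely there are finite sets $\Xi^+(\omega)$ and $\Xi^-(\omega)$, depending respectively on the future and on the past, with the following properties.
\begin{enumerate}[i)]
\item We have $\Xi^\pm(T\omega)=f_0\Xi^\pm(\omega)$, and a given point almost surely belongs to neither set. The two sets are disjoint, have the same constant cardinality $p\geq1$, and alternate on the circle.
\item On the component $U$ of $S^1\setminus\Xi^\pm$ containing $y\in\Xi^\mp$, put
$$\chi^\pm_n=\frac{f^{\pm n}-f^{\pm n}(y)}{(f^{\pm n})'(y)}\qquad(n\geq0).$$
On compact subsets of $U$ we have $(f^{\pm n})'=O(e^{-\lambda n})$, and $\chi^\pm_n$ converges, with error $O(e^{-\lambda n})$ in every $C^k$ norm, to a diffeomorphism $\phi^\pm_\omega:U\to\R$.
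\item On $U$ we have $\phi^\pm_{T^n\omega}\circ f^n=(f^n)'(y)\,\phi^\pm_\omega$ for all $n\in\Z$. As $n\to+\infty$, $(f^n)'(y)$ tends to $0$ if $y\in\Xi^-$ and to $+\infty$ if $y\in\Xi^+$.
\end{enumerate}
\end{prop}

Thus $\fa(\omega)=(\Xi^+,[\phi^+])$. The chart $\phi^+$ depends on the past only through its normalization $\phi^+(y)=0$, $(\phi^+)'(y)=1$, and symmetrically for $\phi^-$.

\begin{proof}
Let $\Xi^\pm$ be the set of points having no neighbourhood whose images by $f^{\pm n}$ shrink exponentially. It is finite by (M2), and non empty because the whole circle cannot shrink. It is equivariant, so its cardinality is constant by ergodicity. By (M1) it almost surely avoids a given point, so the independent sets $\Xi^+$ and $\Xi^-$ are disjoint. If two points of $\Xi^-$ were in the same component of $S^1\setminus\Xi^+$, the smallest gap of $\Xi^-(T^n\omega)$ would tend to $0$, contradicting Poincar\'e recurrence. The same holds with the signs exchanged. This proves i).

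We treat ii) for the sign $+$. Let $I\subset U$ be a compact interval containing $y$ in its interior. Since $\sum_n|f^n(I)|<\infty$, the distortion of $f^n$ on $I$ is bounded. Applying (M1) at a rational point of $I$ gives $(f^n)'=O(e^{-\lambda n})$ on $I$. The intervals $\chi_n^+(I)$ are uniformly bounded, and $\chi^+_{n+1}=g_n\circ\chi^+_n$, where $g_n$ is the map \eqref{zoom} for $f=f_n$, $x=f^n(y)$ and $\rho=(f^n)'(y)$. Hence $\chi^+_n$ converges at the stated speed to a map with positive derivative.

The formula in iii) is obtained by passing to the limit in the definitions. The limit for $y\in\Xi^-$ follows from ii). Consider the finite extension of $(\Omega,T)$ given by the choice of a point $y\in\Xi^+$. There, the forward and backward Birkhoff averages of $\log f_0'(y)$ have the same limit, and it is at least $\lambda$ by ii) for the sign $-$. This gives the limit for $y\in\Xi^+$.

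Finally, suppose that the supremum or the infimum of $\phi^\pm$ on a component were finite. By iii), it would tend to $0$ along the forward or the backward orbit, which again contradicts recurrence. So $\phi^\pm(U)=\R$.
\end{proof}

For $x\in S^1$ let $\Sigma^\pm(\omega,x)=\sum_{n\geq0}(f^{\pm n})'(x)$.

\begin{lem}\label{moment}
There is $\theta\in(0,1]$ such that $\sup_x\E[\Sigma^\pm(\cdot,x)^\theta]<\infty$.
\end{lem}

\begin{proof}
Take the sign $+$ and let $\ell_n(x)=\E\log(f^n)'(x)$. By Proposition \ref{charts} and Fatou's lemma, $\varlimsup\ell_n(x)/n\leq-\lambda$ for every $x$. For a stationary measure $\mu$ we have $\int\ell_1d\mu=\int\frac{\ell_n}{n}d\mu$ for all $n$, hence $\int\ell_1d\mu\leq-\lambda$.

Suppose that $\ell_n(x_n)\geq0$ for infinitely many $n$ and some points $x_n$. Average the laws of $f^k(x_n)$ over $0\leq k<n$. A limit of these averages is a stationary measure with $\int\ell_1d\mu\geq0$, a contradiction. So $\max\ell_{n_0}<0$ for some $n_0$, and then $\sup_x\E[(f^{n_0})'(x)^\theta]<1$ for small $\theta$. By independence, $\sup_x\E[(f^n)'(x)^\theta]$ decays exponentially. We conclude with the inequality $(\sum a_n)^\theta\leq\sum a_n^\theta$.
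\end{proof}

\subsection{Polynomial vector fields}

Let $E(\omega)$ be the space of continuous vector fields on $S^1$ which are polynomial of degree less than $r$ in the chart $\phi^+$ on each component of $S^1\setminus\Xi^+$, and also in the chart $\phi^-$ on each component of $S^1\setminus\Xi^-$.

\begin{prop}\label{rigidity}
Almost surely $E(\omega)=\{0\}$.
\end{prop}

\begin{proof}
We have $E(T\omega)=(f_0)_*E(\omega)$. If the statement fails, then by ergodicity $E(\omega)\neq\{0\}$ almost surely. Let us deduce that $G$ is projective.

\medskip
\emph{Step 1: the change of charts is a power.} Let $A$ be a component of $S^1\setminus(\Xi^+\cup\Xi^-)$. On $A$, the functions $|\phi^+|$ and $|\phi^-|$ are bijections onto $(0,\infty)$, one increasing and the other decreasing. Take $V\in E(\omega)\setminus\{0\}$. If $V$ vanished on an interval, it would vanish on the overlapping domains of the charts one after the other. So it does not vanish identically on $A$.

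Write $V=\sum_{l\leq i}a_lz^l\partial_z$ in the chart $\phi^+$ and $V=\sum_{l\geq j}b_lz^l\partial_z$ in the chart $\phi^-$, with $a_ib_j\neq0$. By Proposition \ref{charts} iii), the expressions of $(f^n)_*V$ on $f^n(A)$ in the two charts of $T^n\omega$ are
$$\sum_{l\leq i}a_l\rho_n^{1-l}z^l\partial_z\qquad\text{and}\qquad\sum_{l\geq j}b_l\sigma_n^{1-l}z^l\partial_z,$$
where $\rho_n\to0$ and $\sigma_n\to\infty$. Up to scalar factors, they converge to $z^i\partial_z$ and $z^j\partial_z$ respectively.

Apply Poincar\'e recurrence in the finite extension of $\Omega$ given by the choice of $A$. Along a subsequence, the interval $f^n(A)$ and its two charts converge to $A$ and its two charts, in $C^1$ on compact subsets. Therefore the field $z^i\partial_z$ of the chart $\phi^+$ is proportional on $A$ to the field $z^j\partial_z$ of the chart $\phi^-$. That is,
$$\frac{d|\phi^+|}{|\phi^+|^i}=c\,\frac{d|\phi^-|}{|\phi^-|^j}\qquad\text{with }c\neq0.$$
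Integrate, and compare the ranges of the two primitives. Either $i=j=1$, or $i$ and $j$ both differ from $1$ and there is no constant of integration. In both cases there are $C,\gamma>0$, depending on $\omega$ and $A$, such that
\begin{equation}\label{power}
|\phi^+|=C|\phi^-|^{-\gamma}\quad\text{on }A.
\end{equation}

\emph{Step 2: $\gamma=1$.} Take $\omega_1,\omega_2$ with the same future and independent pasts. Fix $x\in\Xi^+$ and a side of $x$. On this side, \eqref{power} holds near $x$ for $\omega_1$ and $\omega_2$, with exponents $\gamma_1$ and $\gamma_2$. The charts $\phi^+_{\omega_1}$ and $\phi^+_{\omega_2}$ differ by an affine map. They vanish at different points, since $\Xi^-(\omega_1)$ and $\Xi^-(\omega_2)$ are almost surely disjoint. Writing $\psi_k=\phi^-_{\omega_k}$, we get near $x$, on the chosen side,
$$|\psi_2|^{-\gamma_2}=a|\psi_1|^{-\gamma_1}+b\qquad\text{with }a>0,\ b\neq0.$$
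Both $\psi_k$ are smooth at $x$, with $\psi_k(x)=0$ and $\psi_k'(x)=1$. Hence $\gamma_1=\gamma_2=\gamma$, $a=1$, and
$$|\psi_2|=|\psi_1|-\frac b\gamma|\psi_1|^{1+\gamma}(1+o(1)).$$
As $\psi_2$ is a smooth function of $\psi_1$, the number $\gamma$ is an integer. Exchanging the past and the future, $1/\gamma$ is also an integer. So $\gamma=1$.

\medskip
\emph{Step 3: conclusion.} By Step 2, $\phi^+$ is a M\"obius function of $\phi^-$ on every $A$. Hence $S\phi^+=S\phi^-$ outside $\Xi^+\cup\Xi^-$, and these two functions glue to a smooth function $q_\omega$ on $S^1$. Since $q_\omega$ is the continuous extension of $S\phi^+$, it depends only on the future. In the same way it depends only on the past. So it is almost surely equal to a fixed function $q$. Taking Schwarzian derivatives in Proposition \ref{charts} iii) with $n=1$ gives $(q\circ f)f'^2+Sf=q$ for every $f\in\cS$, hence for every $f\in G$. This contradicts Assumption \ref{A}.
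\end{proof}

We need a quantitative form of this result. For $\beta>0$ let
$$I^\pm(\omega)=\{x\mid\dist(x,\Xi^\pm)\geq3\beta\},\qquad \hat I^\pm(\omega)=\{x\mid\dist(x,\Xi^\pm)\geq\beta\}.$$
Suppose that the points of $\Xi^+\cup\Xi^-$ are at mutual distances at least $7\beta$. Then each of these sets is a union of $p$ arcs, each arc contains the $4\beta$-neighbourhood of a point of $\Xi^\mp$, and the interiors of $I^+$ and $I^-$ cover the circle. Conjugations by charts are always taken arc by arc.

\begin{lem}\label{ineq}
For almost every $\omega$ and every small enough $\beta$, there is $\ep\in(0,\beta)$ with the following property. If the maps $\chi^\pm$ are $\ep$-close to $\phi^\pm$ in $C^{r+1}(\hat I^\pm)$, and if $\|u\|\leq\ep$, then
\begin{equation}\label{key}
\ep\|u\|\leq\sum_{\pm}\ \sup_{\chi^\pm(I^\pm)}\big|D^r\big(\chi^\pm u(\chi^\pm)^{-1}\big)\big|.
\end{equation}
\end{lem}

\begin{proof}
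Consider the continuous vector fields which are polynomial of degree less than $r$ in $\phi^\pm$ on each arc of $I^\pm$, for both signs. They form a finite dimensional space, which decreases to $E(\omega)$ as $\beta\to0$. So this space is trivial for small $\beta$. Fix such a $\beta$.

If the statement fails, there are $\chi^\pm_k\to\phi^\pm$ and $u_k$ such that $t_k=\|u_k\|$ is positive and tends to $0$, while the right side of \eqref{key} is $o(t_k)$. After extraction, $(u_k-\id)/t_k$ converges uniformly to a vector field $V$. The functions
$$h_k^\pm=\big(\chi^\pm_ku_k(\chi^\pm_k)^{-1}-\id\big)/t_k$$
then converge uniformly to the expression of $V$ in the chart $\phi^\pm$, and $D^rh^\pm_k\to0$ uniformly. So $V$ is polynomial of degree less than $r$ in both charts, and $V=0$. Now $h_k^\pm$ and $D^rh^\pm_k$ both tend to $0$ uniformly, hence $h^\pm_k\to0$ in $C^r$ by interpolation. By \eqref{conj} we get $\|u_k\|=o(t_k)$, which is absurd.
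\end{proof}

\begin{Def}
Given $\beta$ and $K>1/\beta$, a sequence $\omega$ is \emph{regular} if:
\begin{enumerate}
\item[\emph{(R1)}] the points of $\Xi^+\cup\Xi^-$ are at mutual distances at least $7\beta$;
\item[\emph{(R2)}] on $\hat I^\pm$ we have $\|\phi^\pm\|_{C^{r+2}}\leq K$, $(\phi^\pm)'\geq1/K$ and, for all $n\geq0$,
$$(f^{\pm n})'\leq Ke^{-\lambda n},\qquad\|\chi^\pm_n-\phi^\pm\|_{C^{r+1}}\leq Ke^{-\lambda n};$$
\item[\emph{(R3)}] the property of Lemma \ref{ineq} holds with $\ep=1/K$.
\end{enumerate}
A time $t$ is \emph{regular} for $\omega$ if $T^t\omega$ is regular.
\end{Def}

For any $\eta>0$ we can choose $\beta$ small, and then $K$ large, so that $\omega$ is regular with probability at least $1-\eta$.

\section{Comparison of two trajectories}\label{sec-compare}

Let $L$ be an upper bound of $|\log f'|$ for $f\in\cS$. We now fix $r\geq2$ such that
\begin{equation}\label{choicer}
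(r-1)\lambda\geq L+3.
\end{equation}
In this section $\beta$ and $K$ are also fixed. Objects attached to a second sequence $\tilde\omega$ carry a tilde.

\subsection{Two estimates on jets}

The first lemma bounds the effect of a conjugation at a point that is well contracted. What matters is that the exponent $L$ does not depend on $r$.

\begin{lem}\label{far}
There is $C_0\geq1$ with the following property. Let $v=f^{\pm s}$ with $s\geq0$, let $x\in S^1$, and let $\Sigma=\Sigma^\pm(\omega,x)$. If $u$ is a diffeomorphism with $\|v^{-1}uv\|\leq1$, then
$$|v^{-1}uv|_x\leq C_0\,\Sigma^re^{Ls}\|u\|.$$
\end{lem}

\begin{proof}
Put $\kappa=c/\Sigma$, where $c$ is a small constant, and $\rho=v'(x)$. Then $\kappa\leq1$, $\kappa\rho\leq1$ and $\rho\geq e^{-Ls}$. The map $h(z)=(v(x+\kappa z)-v(x))/(\kappa\rho)$ is a composition of maps \eqref{zoom} whose scales add up to at most $c$. So it is close to the identity in $C^{r+1}([-2,2])$.

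If $\|u\|\geq\kappa\rho/2$, the claimed bound exceeds $1$ for a suitable $C_0$, and there is nothing to prove. Otherwise let
$$\bar u(z)=\frac{u(v(x)+\kappa\rho z)-v(x)}{\kappa\rho},$$
so that $|\bar u|_0\leq\|u\|/(\kappa\rho)\leq1/2$. In the coordinate $z\mapsto x+\kappa z$, the map $v^{-1}uv$ becomes $h^{-1}\bar uh$. By \eqref{conj},
$$|v^{-1}uv|_x\leq\kappa^{1-r}|h^{-1}\bar uh|_0\leq C\kappa^{-r}\rho^{-1}\|u\|.\qedhere$$
\end{proof}

\begin{lem}\label{block}
There is $C_1$ with the following property. Let $w,\tilde w$ be products of $n\geq1$ elements of $\cS$, and suppose that $\tilde wu=vw$ with $\|u\|,\|v\|\leq1$. Then for every $x$, each of the three numbers
$$d_x(w,\tilde w),\qquad|u|_x,\qquad|v|_{w(x)}$$
is at most $e^{C_1n}$ times the sum of the two others.
\end{lem}

\begin{proof}
The maps $w$, $\tilde w$ and their inverses have $C^{r+1}$ norms at most $e^{Cn}$. Composition with these maps therefore changes distances between the $r$-jets involved by a factor at most $e^{C'n}$. So $d_x(\tilde wu,\tilde w)$ is comparable to $|u|_x$, and $d_x(vw,w)$ is comparable to $|v|_{w(x)}$, up to such factors. It remains to apply the triangle inequality to the three maps $w$, $\tilde w$ and $\tilde wu=vw$.
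\end{proof}

\subsection{Marks}

Let $0<\tau<\beta$. By Ascoli's theorem and (R2), the regular sequences can be partitioned into finitely many measurable pieces as follows. For $\omega,\tilde\omega$ in the same piece, the sets $\Xi^\pm$ and $\tilde\Xi^\pm$ are $\tau$-close, and the charts $\phi^\pm$ and $\tilde\phi^\pm$ are $\tau$-close in $C^{r+1}$ on the $\beta$-neighbourhood of $I^\pm(\omega)$.

\begin{Def}
The \emph{mark} of $\omega$ at time $t$ consists of:
\begin{itemize}
\item the piece containing $T^t\omega$, or the information that $t$ is not regular;
\item the integer parts of $f^t(y)/\tau$ and of $\log(f^t)'(y)/\tau$, for each of the $2p$ points $y$ of $\Xi^+(\omega)$ and $\Xi^-(\omega)$.
\end{itemize}
Here points of the circle are represented in $[0,1)$, and each of the two sets is listed in increasing order.
\end{Def}

Marks have small entropy. Given the mark at time $t$, the mark at time $t'$ has at most $C(2+|t'-t|)^{2p}$ possible values, where $C$ depends on $\beta,K,\tau$. Nevertheless they suffice to keep two trajectories close.

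\begin{prop}\label{fellow}
For every $\delta>0$ there are $\tau\in(0,\beta)$ and $t_0$ such that the following holds.
\begin{enumerate}[i)]
\item Suppose that $\omega$ and $\tilde\omega$ have the same marks at three regular times $0<t<N$, with $t\geq t_0$ and $N-t\geq t_0$. If $\tilde f^Nu_0=u_Nf^N$ with $\|u_0\|,\|u_N\|\leq\tau$, then $u_t=\tilde f^tu_0(f^t)^{-1}$ satisfies $\|u_t\|\leq\delta$.
\item Suppose that $\omega$ and $\tilde\omega$ have the same marks at two regular times $0$ and $t\geq t_0$. If $\fa(\omega)=\fa(\tilde\omega)$, then $u_t=\tilde f^t(f^t)^{-1}$ satisfies $\|u_t\|\leq\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Implied constants depend only on the walk, $\beta$ and $K$. Let $I$ be an arc of $I^\pm(T^t\omega)$. We will write
$$u_t=\tilde\chi^{-1}h\chi\quad\text{on }I,$$
where $\chi$ and $\tilde\chi$ are $O(e^{-\lambda t_0})$-close in $C^{r+1}$ to $\phi^\pm_{T^t\omega}$ and $\phi^\pm_{T^t\tilde\omega}$, and $h$ is $O(\tau)$-close to the identity in $C^r$ on bounded sets. The two limit charts are $\tau$-close near $I$, so $u_t$ is then $O(\tau+e^{-\lambda t_0})$-close to the identity in $C^r(I)$. The arcs $I$ cover the circle, so this will prove the proposition.

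\medskip
i) Let $I$ be an arc of $I^+(T^t\omega)$. Let $y\in\Xi^-(\omega)$ be the point whose image $y_t=f^t(y)$ lies in $I$. Let $\tilde y$ be the point with the same rank in $\tilde\Xi^-$. By the marks, $\tilde y$ is $\tau$-close to $y$ and $\tilde y_t=\tilde f^t(\tilde y)$ is $\tau$-close to $y_t$. Since $u_0(y)$ is within $2\tau$ of $\tilde y$, condition (R2) at time $0$ shows that $u_t(y_t)=\tilde f^t(u_0(y))$ is within $O(\tau)$ of $\tilde y_t$.

Let $\chi$ and $\tilde\chi$ be the maps $\chi^+_{N-t}$ of $T^t\omega$ and $T^t\tilde\omega$. Put $\rho=(f^{t,N})'(y_t)$ and $\tilde\rho=(\tilde f^{t,N})'(\tilde y_t)$. The marks give $\rho/\tilde\rho=1+O(\tau)$, and $\rho\leq1$ if $t_0$ is large. The relation $\tilde f^{t,N}u_t=u_Nf^{t,N}$ means that $u_t=\tilde\chi^{-1}h\chi$, with
$$h(z)=\tilde\chi(u_t(y_t))+\frac{u_N(f^N(y)+\rho z)-u_N(f^N(y))}{\tilde\rho}.$$
This map is $O(\tau)$-close to the identity, as required. The arcs of $I^-(T^t\omega)$ are treated in the same way, by reversing time and exchanging the roles of $0$ and $N$.

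\medskip
ii) Let $I$ be an arc of $I^+(T^t\omega)$, and let $y,\tilde y$ be as above. On the component containing these points we have $\tilde\phi^+=\alpha\circ\phi^+$ for an affine map $\alpha$. The marks at time $0$ show that $\alpha$ is $O(\tau)$-close to the identity. Put $\rho=(f^t)'(y)$ and $\tilde\rho=(\tilde f^t)'(\tilde y)$. By Proposition \ref{charts} iii), we can take
$$\chi=\phi^+_{T^t\omega},\qquad\tilde\chi=\phi^+_{T^t\tilde\omega},\qquad h(z)=\tilde\rho\,\alpha(z/\rho).$$

Now let $I$ be an arc of $I^-(T^t\omega)$. It contains $f^t(x)$ for some $x\in\Xi^+=\tilde\Xi^+$. Let $\chi$ and $\tilde\chi$ be the maps $\chi^-_t$ of $T^t\omega$ and $T^t\tilde\omega$. Near $I$ we have $(f^t)^{-1}=x+\chi/(f^t)'(x)$, and likewise with tildes. So we can take $h(z)=z\,(\tilde f^t)'(x)/(f^t)'(x)$.
\end{proof}

\subsection{The maximum principle}

With $\theta$ and $C_1$ given by Lemmas \ref{moment} and \ref{block}, fix an integer $D\geq1$ such that
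\begin{equation}\label{choiceD}
D\geq2C_1\qquad\text{and}\qquad\theta D>2r\log|\cS|.
\end{equation}
This integer does not depend on $\beta$ or $K$. For a large integer $n$, put $s=Dn$ and $P=2s+n$. A \emph{period} is an interval of time $[t,t']$ with $t\in P\Z$ and $t'=t+P$. Its four \emph{junctions} are
$$t,\qquad a=t+s,\qquad a'=a+n,\qquad t'=a'+s.$$
Its two \emph{spacers} are $f^{t,a}$ and $f^{a',t'}$, and its \emph{block} is $f^{a,a'}$.

For each pair $(w,\tilde w)$ of products of $n$ elements of $\cS$, choose once and for all a point $x_{w,\tilde w}$ where $x\mapsto d_x(w,\tilde w)$ is maximal.

\begin{Def}
A period is \emph{good} for $\omega$ if its four junctions are regular and if, for all pairs $(w,\tilde w)$,
\begin{equation}\label{good}
\Sigma^-(T^a\omega,x_{w,\tilde w})\leq e^{s/r}\qquad\text{and}\qquad\Sigma^+\big(T^{a'}\omega,w(x_{w,\tilde w})\big)\leq e^{s/r}.
\end{equation}
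\end{Def}

By Lemma \ref{moment} and Markov's inequality, \eqref{good} fails with probability $O(|\cS|^{2n}e^{-\theta s/r})$. By \eqref{choiceD}, this tends to $0$ as $n\to\infty$.

\begin{prop}\label{maximum}
For every large enough $n$ there is an integer $j_0$ with the following property. Let $\omega,\tilde\omega\in\Omega$, let $u_0$ be a diffeomorphism, and put $u_t=\tilde f^tu_0(f^t)^{-1}$. Let $\Pi_1,\dots,\Pi_J$ be periods, in increasing order, that are good for $\omega$. Assume that:
\begin{itemize}
\item $\|u_t\|\leq1/K$ at all the junctions of these periods;
\item the spacers of these periods are the same elements of $G$ for $\omega$ and $\tilde\omega$;
\item the letters of $\omega$ and $\tilde\omega$ coincide in all the other periods lying between $\Pi_1$ and $\Pi_J$.
\end{itemize}
Then the block of $\Pi_j$ is the same for $\omega$ and $\tilde\omega$ whenever $j_0<j\leq J-j_0$.
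\end{prop}

\begin{proof}
Let $t<a<a'<t'$ be the junctions of $\Pi_j$, and put
$$U_j=\max(\|u_a\|,\|u_{a'}\|),\qquad M_j=\max(\|u_t\|,\|u_{t'}\|).$$

\emph{Step 1: $M_j$ is much smaller than the neighbouring $U_i$.} Assume $1<j<J$, and let $b$ be $t$ or $t'$. Among the blocks of $\Pi_1,\dots,\Pi_J$, let $b^+$ be the beginning of the first one after $b$, and let $b^-$ be the end of the last one before $b$. Then $|b^\pm-b|\geq s$. By hypothesis $F^\pm=f^{b,b^\pm}$ is equal to $\tilde f^{b,b^\pm}$, so
$$u_{b^\pm}=F^\pm u_b(F^\pm)^{-1}.$$
Let $\chi^\pm$ be the map $\chi^\pm_{|b^\pm-b|}$ of $T^b\omega$. For large $n$ it is $1/K$-close to $\phi^\pm_{T^b\omega}$ by (R2). On each arc, $F^\pm$ equals a constant plus $\rho\chi^\pm$, with $\rho\leq Ke^{-\lambda s}$. So $\chi^\pm u_b(\chi^\pm)^{-1}$ is the map $u_{b^\pm}$ magnified by the factor $1/\rho$, and its $r$-th derivative is at most $\rho^{r-1}\|u_{b^\pm}\|$. By (R3),
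\begin{equation}\label{step1}
M_j\leq2K^re^{-(r-1)\lambda s}\max(U_{j-1},U_j,U_{j+1}).
\end{equation}

\emph{Step 2: $U_j$ is not too large compared with $M_j$.} Put $B=C_0e^{(L+1)s}M_j$. Since the spacers agree, we have $u_a=v^{-1}u_tv$ with $v=f^{a,t}$, and $u_{a'}=v^{-1}u_{t'}v$ with $v=f^{a',t'}$. Lemma \ref{far} gives
\begin{equation}\label{farfield}
\begin{array}{ll}
|u_a|_x\leq B&\text{if }\ \Sigma^-(T^a\omega,x)\leq e^{s/r},\\[2pt]
|u_{a'}|_x\leq B&\text{if }\ \Sigma^+(T^{a'}\omega,x)\leq e^{s/r}.
\end{array}
\end{equation}
Let $w$ and $\tilde w$ be the blocks of $\Pi_j$ for $\omega$ and $\tilde\omega$, so that $\tilde wu_a=u_{a'}w$. By \eqref{good}, the first bound in \eqref{farfield} applies at $x_{w,\tilde w}$ and the second at its image by $w$. Lemma \ref{block} at this point yields
\begin{equation}\label{distance}
d(w,\tilde w)\leq2e^{C_1n}B.
\end{equation}

Now let $x$ be any point of the circle. If $x\in I^-(T^a\omega)$, then by (R2) the first bound in \eqref{farfield} applies at $x$, for large $n$. Otherwise $x$ is within $3\beta$ of a point of $\Xi^-(T^a\omega)$. By (R1) and (R2), $w(x)$ is then within $\beta$ of a point of $\Xi^-(T^{a'}\omega)$. So $w(x)\in I^+(T^{a'}\omega)$, and the second bound applies at $w(x)$.

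In both cases, one of $|u_a|_x$ and $|u_{a'}|_{w(x)}$ is at most $B$. By Lemma \ref{block} and \eqref{distance}, the other is at most $3e^{2C_1n}B$. As $2C_1n\leq s$, we obtain
\begin{equation}\label{step2}
U_j\leq3C_0e^{(L+2)s}M_j.
\end{equation}

\emph{Step 3: conclusion.} By \eqref{step1}, \eqref{step2} and \eqref{choicer}, for large $n$ and $1<j<J$,
$$U_j\leq6C_0K^re^{-s}\max(U_{j-1},U_j,U_{j+1})\leq\tfrac12\max(U_{j-1},U_j,U_{j+1}).$$
All the $U_j$ are at most $1$. By induction on $i$, we get $U_j\leq2^{-i}$ for $i<j\leq J-i$. For such $j$, Lemma \ref{block} gives $d(w,\tilde w)\leq2e^{C_1n}2^{-i}$. There are only finitely many products of $n$ elements of $\cS$. Choose $j_0$ such that $2e^{C_1n}2^{-j_0}$ is less than the distance between any two distinct ones. Then $w=\tilde w$ for $j_0<j\leq J-j_0$.
\end{proof}

The integer $j_0$ may be enormous. This is harmless, because we will let the length of the word tend to infinity while $n$ is fixed.

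\section{Proof of the main results}\label{sec-proofs}

We will use the following remark twice. Let $Y$ be a random variable. Suppose that, outside a null set, any two outcomes with the same value of $Y$ give $\delta$-related values of $f^{a,b}$, where $a<b$. Then
\begin{equation}\label{hidden}
H(f^{a,b}\mid Y)\leq e_{b-a}(\delta).
\end{equation}
Indeed, the set of values of $f^{a,b}$ having positive conditional probability given $Y$ is a function of $Y$, and it is admissible in the definition of $e_{b-a}(\delta)$.

\subsection{Entropy at small scales}

\begin{proof}[Proof of Theorem \ref{entropy}]
Take $r$ as in \eqref{choicer}. Let $\eta>0$, and choose $\beta$ and $K$ so that a time is regular with probability at least $1-\eta$. Let $0<\delta\leq1/K$, and let $\tau$ and $t_0$ be given by Proposition \ref{fellow}. Take $n$ so large that $P\geq t_0$, that Proposition \ref{maximum} applies, and that \eqref{good} fails with probability at most $\eta$.

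Let $N$ be large, and let $Z$ be a random set admissible in the definition of $e_N(\tau)$. We realize $Z$ on an extension of $\Omega$. There are $k=\lfloor N/P\rfloor$ periods in $[0,N]$. Call one of them \emph{active} if it is good, if it is neither the first nor the last, and if the times $0$ and $N$ are regular. Each period other than the first and the last is active with probability at least $1-7\eta$.

Let $Y_1$ be the following data:
\begin{itemize}
\item the set $Z$;
\item the marks at all the junctions of the $k$ periods and at time $N$, together with the list of active periods;
\item the letters $f_i$, $0\leq i<N$, lying outside the active periods.
\end{itemize}
The second item has entropy at most $C(k+1)\log P$, where $C$ does not depend on $n$ or $N$. Given the second item, the third has entropy at most $(7\eta N+3P)\log|\cS|$.

Consider two outcomes with the same $Y_1$, with underlying sequences $\omega$ and $\tilde\omega$. Both $f^N$ and $\tilde f^N$ belong to $Z$, so $\tilde f^Nu_0=u_Nf^N$ with $\|u_0\|,\|u_N\|\leq\tau$. Put $u_t=\tilde f^tu_0(f^t)^{-1}$. By Proposition \ref{fellow} i),
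\begin{equation}\label{small}
\|u_t\|\leq\delta\quad\text{at all the junctions of the active periods.}
\end{equation}
Since $\tilde f^{a,b}u_a=u_bf^{a,b}$, the spacers of $\omega$ and $\tilde\omega$ are $\delta$-related in the active periods. In the other periods they are equal. By \eqref{hidden}, each of the $2k$ spacers has conditional entropy at most $e_s(\delta)$ given $Y_1$.

Let $Y_2$ consist of $Y_1$, of all the spacers, and of the blocks of the first $j_0$ and the last $j_0$ active periods. Two outcomes with the same $Y_2$ satisfy \eqref{small}, and hence all the hypotheses of Proposition \ref{maximum}. So all their blocks coincide, and $f^N=\tilde f^N$. Thus $Y_2$ determines $f^N$, and
$$H(f^N\mid Z)\leq C(k+1)\log P+(7\eta N+3P)\log|\cS|+2k\,e_s(\delta)+2j_0n\log|\cS|.$$
Take the supremum over $Z$, divide by $N$, and let $N\to\infty$. We get
$$e(\tau)\leq\frac{C\log P}{P}+7\eta\log|\cS|+\frac{2D}{2D+1}\cdot\frac{e_s(\delta)}{s}.$$
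Let $e_*=\lim_{\delta\to0}e(\delta)$, so that $e_*\leq e(\tau)$. Letting $n\to\infty$ gives
$$e_*\leq7\eta\log|\cS|+\frac{2D}{2D+1}\,e(\delta).$$
Now let $\delta\to0$, and then $\eta\to0$. Since $D$ depends on neither, $e_*\leq\frac{2D}{2D+1}e_*$. As $e_*$ is finite, it is zero.
\end{proof}

\subsection{Identification of the boundary}

We recall the entropy criterion of Kaimanovich \cite[Section 4]{Kaim}. Let $w_N=g_1\cdots g_N$ be a random walk on a countable group, whose step distribution has finite entropy. Let $\mathfrak b$ be a measurable map from the sequences of increments to a standard Borel space on which the group acts, such that $\mathfrak b(g_1,g_2,\dots)=g_1\mathfrak b(g_2,g_3,\dots)$ almost surely. Then this space, endowed with the law of $\mathfrak b$, is the Poisson boundary if and only if $H(w_N\mid\mathfrak b)=o(N)$.

\begin{proof}[Proof of Theorem \ref{main}]
By the criterion, applied to $w_N=(f^N)^{-1}$, it suffices to prove that $H(f^N\mid\fa)=o(N)$. Given $\eta>0$, choose $\beta$ and $K$ as in the previous proof. Given $\delta>0$, choose $\tau$ and $t_0$ by Proposition \ref{fellow}.

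For $N\geq t_0$, let $Y$ consist of $\fa$, of the marks at times $0$ and $N$, and also of $f^N$ in case one of these two times is not regular. By Proposition \ref{fellow} ii), two outcomes with the same $Y$ give $\delta$-related values of $f^N$. Hence, by \eqref{hidden},
$$H(f^N\mid\fa)\leq H(Y\mid\fa)+H(f^N\mid Y)\leq O(\log N)+2\eta N\log|\cS|+e_N(\delta).$$
Therefore
$$\varlimsup_{N\to\infty}\frac{H(f^N\mid\fa)}{N}\leq2\eta\log|\cS|+e(\delta).$$
By Theorem \ref{entropy}, the right side can be made arbitrarily small.
\end{proof}

\begin{proof}[Proof of Corollary \ref{thompson}]
The action of Thompson's group preserves no probability measure. If it were projective, then by Remark \ref{proj} and simplicity the group would embed in $\PSL$. This is impossible, because finitely generated linear groups are residually finite, while this group is finitely generated, infinite and simple. So Theorem \ref{main} applies.
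\end{proof}

\begin{proof}[Proof of Corollary \ref{free}]
In a free semigroup, the letter $f_k$ can be read off $f^n$ for every $n>k$, by a rule that does not depend on $n$. It is therefore measurable with respect to the Poisson boundary. By Theorem \ref{main}, it is almost surely a function of $\fa(\omega)$.
\end{proof}

\end{document}
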